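# The Ising Two-Matrix Model and Beyond: Spectra of Arbitrary Observables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local eigenvalue statistics of an arbitrary self-adjoint noncommutative polynomial $Q$ in the matrices of a Hermitian multi-matrix model, without assuming that the potential is small or convex. At most energies, in the sense of Lebesgue measure, the limit is a union of independent sine processes, one for each real branch of the maximal decomposition $Q=f(R)$. The key step is a theorem in free probability: under finite free Fisher information, $Q$ has an absolutely continuous distribution, and its relative commutant is generated by $R$. For the two-matrix model we also show that every observable has an algebraic spectral curve. In particular, Ising maps with any periodic boundary condition have an algebraic generating function.

## 1. Introduction

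Our object of study is the probability measure

$$
\frac1{Z_N}\,\mathbf 1\{\|\mathbf X\|<K\}\,\exp\big(-N\operatorname{Tr}P(X_1,\dots,X_k)\big)\,dX_1\cdots dX_k \tag{1.1}
$$

on $k$-tuples of $N\times N$ Hermitian matrices. Here $P$ is a self-adjoint polynomial in noncommuting variables, $\|\mathbf X\|=\max_l\|X_l\|$, and $K\in(0,\infty]$. The guiding example is the *two-matrix model*

$$
P=V(x)+W(y)-\tfrac{\tau}{2}(xy+yx), \tag{1.2}
$$

which for quartic $V,W$ is Kazakov's Ising model on random surfaces [Kaz]. Duits, Hayford and Lee computed its genus zero free energy [DHL1] and its double scaling limit [DHL3] by means of biorthogonal polynomials. In [DHL1] they single out the large-$N$ analysis of the general two-matrix model as an important open problem.

Biorthogonal polynomials appear once the relative position of the eigenvectors of $X$ and $Y$ is integrated out. They therefore describe the spectra of $X$ and $Y$, but not those of observables such as $X+Y$ or $XY+YX$. Even for $X$, the Riemann–Hilbert proofs of universality in [DK, DKM] require special potentials. For general $P$, Figalli and Guionnet [FG] proved universality when the interaction is small, and they also treated polynomials close to a single variable. For independent Wigner matrices, local laws for polynomials were obtained in [EKN], and bulk universality for noncomposite polynomials was recently proved in [PW]. We know of no result that allows both an arbitrary interaction and an arbitrary observable.

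Observables also matter in enumerative combinatorics, where they are boundary conditions. The planar limit of $\frac1N\operatorname{Tr}Q^n$ counts Ising-decorated discs whose boundary spins spell the words of $Q^n$. The choices $Q=X$, $X+Y$ and $XY$ give the fixed, free and alternating boundaries. Algebraicity is classical for the fixed boundary [Eyn], and was recently established for the alternating one by Baillard, Carrance and Eynard [BCE].

### 1.1. Observables & noncommutative laws

Let $\mathcal A=\mathbb C\langle x_1,\dots,x_k\rangle$, with $x_l^*=x_l$. An *observable* is a nonconstant self-adjoint $Q\in\mathcal A$. By Bergman's theorem [Ber], the centralizer of $Q$ in $\mathcal A$ equals $\mathbb C[R]$ for some $R\in\mathcal A$. The centralizer is stable under $*$, so we may take $R=R^*$. Thus

$$
Q=f(R),\qquad f\text{ a real polynomial},
$$

and **we keep this meaning of $f$ and $R$ throughout**. We call $Q$ *noncomposite* if $\deg f=1$. This holds whenever the top homogeneous part of $Q$ is not a multiple of a proper power, for instance for $x+y$, $xy+yx$, $i[x,y]$, $xyx$ and $x^2+y^2$.

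**Definition 1.1.** The model (1.1) is *confined* if $\mathbb P(\|\mathbf X\|\le K_0)\to1$ for some constant $K_0<K$.

This is our only hypothesis. Appendix A verifies it, with $K=\infty$, for $P=\sum_l c_lx_l^{d_l}$ plus arbitrary terms of lower weighted degree. See also [GM].

The *empirical law* is the functional $\varphi_N(a)=\frac1N\operatorname{Tr}a(\mathbf X)$ on $\mathcal A$. In a confined model it is tight. It is not known to converge in general, and its limit points may be random.

For a word $u$, put $\partial_lu=\sum_{u=ax_lb}a\otimes b$, and extend linearly. We shall see that every limit point $\varphi$ satisfies the *Schwinger–Dyson equations*

$$
\varphi(\xi_la)=\varphi\otimes\varphi(\partial_la),\qquad a\in\mathcal A,\quad 1\le l\le k, \tag{1.3}
$$

where $\xi_l\in\mathcal A$ is the gradient of $\operatorname{Tr}P$ with respect to $X_l$.

### 1.2. Main result

Let $q_1\le\dots\le q_N$ be the eigenvalues of $Q(\mathbf X)$, and put $\Pi_N^E=\sum_i\delta_{N(q_i-E)}$. Point configurations carry the vague topology. The *sine process* of intensity $\varrho$ is the determinantal process with kernel $\frac{\sin\pi\varrho(s-t)}{\pi(s-t)}$. It is empty if $\varrho=0$.

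**Theorem 1.1.** *Consider a confined model and an observable $Q=f(R)$. Let $N\to\infty$ along a sequence for which $\varphi_N$ converges in distribution to $\varphi$. Then, almost surely, the distribution of $R$ under $\varphi$ has a density $\varrho$.*

*Let $\mathbb S_{\varphi,E}$ be the law of a union of independent sine processes with intensities*

$$
\varrho(r)/|f'(r)|,\qquad r\in\mathbb R,\quad f(r)=E .
$$

*Then, for every bounded continuous function $F$ and every bounded interval $I$,*

$$
\lim_{N\to\infty}\int_I\Big|\,\mathbb E\,F(\varphi_N,\Pi_N^E)-\mathbb E\!\int F(\varphi,\Pi)\,\mathbb S_{\varphi,E}(d\Pi)\Big|\,dE=0. \tag{1.4}
$$

The absolute value in (1.4) is inside the integral. Hence, along a further subsequence, convergence holds at almost every fixed energy. The following consequence involves no subsequence and no limiting density.

**Corollary 1.1.** *In a confined model, let $Q$ be noncomposite. Then the empirical distribution of the gap ratios $(q_{i+2}-q_{i+1})/(q_{i+1}-q_i)$ converges weakly, in probability, to the law of the ratio of two consecutive gaps in the sine process.*

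**Remark 1.1.** *Scope.* We make no claim at a prescribed energy, at spectral edges, or in the double scaling regime of [DHL3]. For independent Wigner matrices and noncomposite $Q$, the theorem of [PW] is sharper, since it excludes only finitely many bulk energies. The new features of Theorem 1.1 are the arbitrary interaction and the treatment of every observable.

### 1.3. Associated operator algebras & spectral curves

Let $(\mathsf M,\varphi)$ be a von Neumann algebra with a faithful normal tracial state, generated by self-adjoint elements $x_1,\dots,x_k$. The tuple has *finite free Fisher information* if (1.3) holds for some $\xi_l\in L^2(\mathsf M)$. We identify polynomials with their values in $\mathsf M$.

**Theorem 1.2.** *Assume finite free Fisher information, and let $Q=f(R)$ be an observable. Then:*

1. *the distributions of $R$ and $Q$ are absolutely continuous;*
2. *the elements of $\mathsf M$ commuting with $Q$ are exactly those of $W^*(R)$. In particular, $W^*(Q)$ is maximal abelian if $Q$ is noncomposite.*

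Under this hypothesis it was known that $Q$ has no atoms [MSW, CS] and has a Hölder continuous distribution function [BM]. Non-singularity was obtained in [CS] under stronger assumptions. Part 2 is an analytic version of Bergman's theorem.

For the two-matrix model we can say more. The next statement is purely algebraic, so it also applies to generating series of maps.

**Theorem 1.3.** *Let $\mathbb K$ be a field of characteristic zero. In (1.2), let $\tau\in\mathbb K\setminus\{0\}$, and let $V,W$ have coefficients in $\mathbb K$ and degrees at least $2$, not both equal to $2$. Let $\varphi:\mathbb K\langle x,y\rangle\to\mathbb K$ be a unital tracial linear functional satisfying (1.3). Then, for every $Q\in\mathbb K\langle x,y\rangle$, the series $\sum_{n\ge0}\varphi(Q^n)z^n$ is algebraic over $\mathbb K(z)$.*

For planar Ising maps, (1.3) is Tutte's equation. All moments lie in the field generated by the couplings and the fixed-boundary moments $\varphi(x^j)$ (see (5.3)), and the latter are algebraic in the couplings [Eyn, Ch. 8]. Taking $Q$ to be a word, we conclude that *every periodic boundary condition has an algebraic generating function*. For free variables, the analogous results are in [SS, And].

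**Corollary 1.2.** *In (1.2), let $K=\infty$ and $\tau\in\mathbb R\setminus\{0\}$. Let $V,W$ be real, of even degrees at least $4$, with positive leading coefficients. Then $\varphi_N$ converges in probability to a deterministic law, and (1.4) holds along the full sequence. The limiting distribution of every observable has an algebraic Stieltjes transform. It is carried by finitely many open intervals, on which its density is positive and real analytic.*

### 1.4. Strategy of the proof and notations

The loop equations for an observable do not close, because they involve the matrix elements of other polynomials in its eigenbasis. We first show that $R$ has the smallest possible commutant. This is a form of quantum ergodicity: near most energies, every polynomial acts on the eigenvectors of $R$ as a scalar. The loop equations then close, and reduce to those which Bourgade and Huang [BH] showed to characterize the sine process.

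Section 2 proves Theorem 1.1, assuming Theorem 1.2. Section 3 contains two lemmas on the free skew field, and Section 4 uses them to prove Theorem 1.2. Section 5 treats the two-matrix model.

We use the following notations.

- Fix $l$ and a word $u_0$ such that $x_lu_0$ is a word of maximal length occurring in $R$. Write $\partial=\partial_l$, $\xi=\xi_l$ and $\partial b=\sum b'\otimes b''$. Then
$$
\partial R=\sum_uL_u\otimes u,\qquad L_u\in\mathcal A,\qquad L_{u_0}\in\mathbb C\setminus\{0\}. \tag{1.5}
$$
**Sums over $u$ run over the words of length less than $\deg R$**, unless stated otherwise.
- $\mu$ is the distribution of $R$ under $\varphi$, and $\mathsf E_R$ is the conditional expectation onto $W^*(R)$. We write $\mathsf E_Ra$ as the function $r\mapsto\omega_r(a)$ of $R$, and put
$$
\sigma_b(r)=\sum_u\omega_r(L_u)\,\omega_r(bu).
$$
- $g_z(a)=\varphi(a(R-z)^{-1})=\int\frac{\omega_r(a)}{r-z}\,d\mu(r)$, and $m(z)=g_z(1)$.
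- For a linear functional $g$,
$$
\mathcal Q_b(g,\varphi)=\sum_ug(L_u)g(bu)+g(b\xi)-\sum g(b')\varphi(b'').
$$

Equation (1.3) extends to products of polynomials and resolvents, by expansion at infinity and analytic continuation. Applied to $(R-z)^{-1}b$, it gives

$$
\mathcal Q_b(g_z,\varphi)=0,\qquad z\notin\mathbb R,\quad b\in\mathcal A. \tag{1.6}
$$

## 2. Calculation of the local statistics

### 2.1. Proof of Theorem 1.1

We state two propositions and a known theorem, and deduce Theorem 1.1 from them. Let $\varphi$ be the law of a bounded tuple satisfying (1.3). By Theorem 1.2, $d\mu=\varrho\,dr$. Set $\omega_r=0$ where $\varrho(r)=0$, and put $m_\pm(r)=m(r\pm i0)$.

For almost every $r$ we have $g_{r+i0}-g_{r-i0}=2\pi i\varrho(r)\omega_r$. So there is a functional $h_r$ such that

$$
g_{r\pm i0}=h_r+m_\pm(r)\,\omega_r .
$$

These boundary values are jointly measurable in $(\varphi,r)$. By (1.6), the polynomial $s\mapsto\mathcal Q_b(h_r+s\omega_r,\varphi)$ vanishes at $s=m_\pm$. Its leading coefficient is $\sigma_b(r)$, so

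$$
\mathcal Q_b(h_r+s\omega_r,\varphi)=\sigma_b(r)(s-m_+)(s-m_-). \tag{2.1}
$$

Where $\varrho=0$, both sides vanish.

**Proposition 2.1.** *For $\mu$-almost every $r$ there is a word $b$ with $\sigma_b(r)\ne0$.*

This is proved in Section 4.1. Next, let $I$ be a compact interval containing no critical value of $f$. The real solutions of $f(r)=E$ form smooth branches $r_1(E),\dots,r_J(E)$ on $I$. For $w\notin\mathbb R$, put

$$
\mathsf G_j(w)=\big(N(R(\mathbf X)-r_j(E))-w\big)^{-1},\qquad s_j^N(w)=\operatorname{Tr}\mathsf G_j(w).
$$

Note that $\|\mathsf G_j(w)\|_{HS}^2=\operatorname{Im}s_j^N(w)/\operatorname{Im}w$.

**Proposition 2.2.** *Take a deterministic sequence of tuples with $\|\mathbf X\|\le K_0$ and $\varphi_N\to\varphi$. For $a\in\mathcal A$ and $w,w'\notin\mathbb R$, the following functions of $E\in I$ tend to zero in measure:*

$$
\operatorname{Tr}\big(a\,\mathsf G_j(w)\big)-h_{r_j}(a)-\omega_{r_j}(a)\,s_j^N(w), \tag{2.2}
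$$

$$
\big\|\mathsf G_i(w')\,a\,\mathsf G_j(w)-\delta_{ij}\,\omega_{r_j}(a)\,\mathsf G_j(w')\mathsf G_j(w)\big\|_{HS}. \tag{2.3}
$$

This is proved in Section 2.2.

A Nevanlinna function is *particle-generated* if its representing measure is a locally finite point configuration. We extend such functions to the lower half-plane by $s(\bar w)=\overline{s(w)}$, and write

$$
\Delta_s(w',w)=\partial_{w'}\frac{s(w')-s(w)}{w'-w}.
$$

**Theorem 2.1** ([BH, Theorem 1.5], with $\beta=2$). *Let $s$ be a random particle-generated Nevanlinna function whose values have moments of all orders. Suppose that, for all $n\ge0$ and all non-real $w,w_1,\dots,w_n$,*

$$
\mathbb E\Big[(s(w)^2+1)\prod_js(w_j)+\sum_j\Delta_s(w_j,w)\prod_{i\ne j}s(w_i)\Big]=0 .
$$

*Then the poles of $s$ form a sine process of intensity $1/\pi$.*

We also use Kolmogorov's weak-type inequality. For a finite complex measure $\nu$,

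$$
\operatorname{Leb}\Big\{r\in\mathbb R:\Big|\int\frac{d\nu(\lambda)}{\lambda-r-z}\Big|>t\Big\}\le\frac{C\|\nu\|}{t}. \tag{2.4}
$$

The bound is uniform in $z\notin\mathbb R$, and it also holds for boundary values.

*Proof of Theorem 1.1.*

**Step 1: integration by parts.** Let $v$ be a product of polynomials and resolvents. Let $D_v$ denote the derivative in $X_l$ in the direction $v$, extended complex-linearly to non-Hermitian directions. For Lipschitz $\Phi$ with compact support in $\{\|\mathbf X\|<K\}$,

$$
\mathbb E\big[\Phi\,\big(\varphi_N(\xi_lv)-\varphi_N\otimes\varphi_N(\partial_lv)\big)\big]=N^{-2}\,\mathbb E[D_v\Phi]. \tag{2.5}
$$

Let $\chi$ be a smooth function of $\|\mathbf X\|$, equal to $1$ on $[0,K_0]$ and compactly supported in $[0,K)$. Take $v\in\mathcal A$ and $\Phi=\chi\Psi(\varphi_N)$, where $\Psi$ is a smooth bounded function of finitely many moments. The right side of (2.5) is then $O(N^{-2})$. Hence $\varphi$ satisfies (1.3) almost surely, and Theorem 1.2 provides the density $\varrho$.

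By Skorokhod's theorem we may assume that, almost surely, $\varphi_N\to\varphi$ and $\|\mathbf X\|\le K_0$ for large $N$.

**Step 2: limit points.** It suffices to treat a real $F$ and an interval $I$ as above. It also suffices to prove (1.4) with the absolute value replaced by multiplication by an arbitrary measurable $\zeta_N:I\to[-1,1]$.

Let $E$ be uniform on $I$ and independent of the matrices. By (2.4), the values $s_j^N(i)$ are tight. Hence the Nevanlinna functions $s_j^N$ are tight for locally uniform convergence. Pass to a subsequence along which

$$
\big(\varphi,E,\zeta_N(E),s_1^N,\dots,s_J^N\big)\Longrightarrow(\varphi,E,\zeta,s_1,\dots,s_J).
$$

The functions $s_j$ are particle-generated, and the associated configurations converge vaguely. The law of $(\varphi,E)$ does not depend on $N$. By Lusin's theorem, we may therefore append any measurable function of $(\varphi,E)$ to this convergence. The quantities (2.2) and (2.3) tend to zero in probability.

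We claim that, given $\mathcal G=\sigma(\varphi,E,\zeta,s_2,\dots,s_J)$, the poles of $s_1$ form a sine process of intensity $\varrho(r_1)$.

Where $\varrho(r_1)=0$, (2.2) with $a=1$ shows that $s_1$ is a real constant, and the claim holds.

**Step 3: the limiting loop equation.** Fix a word $b$ and $w\notin\mathbb R$. Put $v=N\mathsf G_1(w)b$ and $g^N(a)=\operatorname{Tr}(a\mathsf G_1(w))$. The expression multiplying $\Phi$ in (2.5) is now $\mathcal Q_b(g^N,\varphi_N)$. Take

$$
\Phi=\chi\,\Psi(\varphi_N,E,\zeta_N)\,\Theta .
$$

Here $\Psi$ is smooth and bounded as before. The factor $\Theta$ is a compactly supported $C^1$ function of finitely many values $s_j^N(w_n)$ and of those values $g^N(a)$ that occur in $\mathcal Q_b$. The list $(w_n)$ contains $w$ and is closed under conjugation.

Since $\|v\|=O(N)$, derivatives of $\chi\Psi$ contribute $O(1/N)$ to (2.5). The arguments of $\Theta$, and their conjugates, have the form $\operatorname{Tr}(a\mathsf G_j(w'))$. By (1.5),

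$$
N^{-2}D_v\operatorname{Tr}\big(a\mathsf G_j(w')\big)=-\sum_u\operatorname{Tr}\big[\mathsf G_j(w')\,a\,\mathsf G_j(w')\,L_u\,\mathsf G_1(w)\,bu\big]+O(1/N)
$$

on the support of $\Phi$. The right side is bounded there, because the Hilbert–Schmidt norms of the resolvents are bounded.

Apply (2.3) to $L_u$, then to $a$, then to $bu$, and use $\operatorname{Tr}\mathsf G_1(w')^2\mathsf G_1(w)=\Delta_{s_1^N}(w',w)$. Up to an error tending to zero in probability, the right side equals

$$
-\delta_{j1}\,\omega_{r_1}(a)\,\sigma_b(r_1)\,\Delta_{s_1^N}(w',w).
$$

By (2.2), the limit of $g^N(a)$ is $h_{r_1}(a)+\omega_{r_1}(a)s_1(w)$. Let $\tilde\Theta$ be the result of making this substitution in $\Theta$. Bounded convergence, (2.1) and the chain rule give

$$
\mathbb E\Big[\Psi\,\sigma_b(r_1)\Big(\tilde\Theta\,(s_1(w)-m_+)(s_1(w)-m_-)+\sum_n\Delta_{s_1}(w_n,w)\,\partial_n\tilde\Theta\Big)\Big]=0 .
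$$

Here $\partial_n$ is the Wirtinger derivative with respect to the value $s_1(w_n)$, and $m_\pm=m_\pm(r_1)$.

No derivative falls on the branches $j\ne1$. Since $\Psi$ and the dependence on those branches are arbitrary, we may condition on $\mathcal G$. After conditioning, $h_{r_1}$ and $\omega_{r_1}$ are fixed. So a sufficiently wide cutoff in the variables $g^N(a)$ equals $1$ on any given compact set of values of $s_1(w)$.

Where $\varrho(r_1)>0$, choose $b$ by Proposition 2.1 and divide by $\sigma_b$. Writing $s=s_1$, we obtain

$$
\mathbb E\Big[\Theta\,(s(w)-m_+)(s(w)-m_-)+\sum_n\Delta_s(w_n,w)\,\partial_n\Theta\ \Big|\ \mathcal G\Big]=0 \tag{2.6}
$$

for every $C^1_c$ function $\Theta$ of the values $s(w_n)$. Using countable dense families of points and functions, we may assume that (2.6) holds for all choices simultaneously.

**Step 4: moments.** Expectations in this step are conditional on $\mathcal G$. For finite $N$,

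$$
|\Delta_{s_1^N}(w',w)|\le C_{w,w'}\|\mathsf G_1(w)\|_{HS}^2 .
$$

Hence $|\Delta_s(w',w)|\le C_{w,w'}|s(w)|$ in the limit.

Put $S=s(w)$ and $\psi=\psi_0(|S|/A)$, where $\psi_0$ is a smooth cutoff equal to $1$ near $0$, with values in $[0,1]$. For an integer $p\ge2$, take $\Theta=\bar S^{p}S^{p-2}\psi^{2p}$ in (2.6). Its derivatives are bounded by $C|S|^{2p-3}\psi^{2p-1}$, uniformly in $A$. With $Y=|S|\psi$, we obtain

$$
\mathbb EY^{2p}\le C\big(\mathbb EY^{2p-1}+\mathbb EY^{2p-2}\big).
$$

By Hölder's inequality, $\mathbb EY^{2p}$ is bounded independently of $A$. Thus $s(w)$ has moments of all orders, and (2.6) extends to polynomial $\Theta$.

Put $\kappa=\pi\varrho(r_1)=\operatorname{Im}m_+$. The function $\kappa^{-1}\big(s(w/\kappa)-\operatorname{Re}m_+\big)$ now satisfies the hypotheses of Theorem 2.1. This proves the claim.

**Step 5: conclusion.** The claim holds for each branch. So, given $(\varphi,E,\zeta)$, the $J$ limiting configurations are independent sine processes.

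If $N(f(\lambda)-E)$ stays bounded, then $\lambda=r_j+O(1/N)$ for some $j$, and

$$
N(f(\lambda)-E)=f'(r_j)\,N(\lambda-r_j)+O(1/N).
$$

Therefore the limit of $\Pi_N^E$ has conditional law $\mathbb S_{\varphi,E}$. This holds for every limit point, which proves (1.4). ∎

### 2.2. Proof of Proposition 2.2

Left and right multiplication by $R$ are commuting self-adjoint operators on $L^2(\mathsf M)$. For $e\in\mathcal A$, let $\nu_e$ be their joint spectral measure at the vector $e$.

The spectral projection of the set $\{f(\lambda)=f(\lambda')\}$ is the projection onto the vectors commuting with $Q$. By Theorem 1.2, these vectors form $L^2(W^*(R))$. Hence

$$
\nu_e\{\lambda=\lambda'\}=\|\mathsf E_Re\|_2^2,\qquad \nu_e\{f(\lambda)=f(\lambda'),\ \lambda\ne\lambda'\}=0. \tag{2.7}
$$

Let $\lambda_n$ be the eigenvalues of $R(\mathbf X)$, and let $e_{nn'}$ be the entries of $e(\mathbf X)$ in an eigenbasis. The measures

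$$
\nu_e^N=\frac1N\sum_{n,n'}|e_{nn'}|^2\,\delta_{(\lambda_n,\lambda_{n'})}
$$

have uniformly bounded supports and moments $\varphi_N(e^*R^peR^{p'})$. So they converge weakly to $\nu_e$.

Fix $\varepsilon>0$ and a compact interval containing the spectra and all $r_j(I)$. Choose a polynomial $p$ within $\varepsilon$ of $r\mapsto\omega_r(a)$ in $L^2(\mu+\operatorname{Leb})$ on this interval. Put $e=a-p(R)$. By (2.7),

$$
\limsup_N\nu_e^N\{\lambda=\lambda'\}\le\nu_e\{\lambda=\lambda'\}\le\varepsilon^2. \tag{2.8}
$$

*Proof of (2.2).* Write $r=r_j(E)$, $z=r+w/N$ and $p[\lambda,z]=\frac{p(\lambda)-p(z)}{\lambda-z}$. The quantity (2.2) equals

$$
\frac1N\sum_n\frac{e_{nn}}{\lambda_n-z}-g_{r+i0}(e)+\big(p(z)-\omega_r(a)\big)s_j^N(w)-\big(p(r)-\omega_r(a)\big)m_+(r)+\varphi_N(p[R,z])-\varphi(p[R,r]).
$$

By (2.8) and Cauchy–Schwarz, the first two terms are Stieltjes transforms of measures of total variation at most $\varepsilon+o(1)$. So they are small in measure by (2.4). The next two terms are small in measure by the choice of $p$, since (2.4) also controls $s_j^N(w)$ and $m_+$. The final difference tends to zero uniformly. Let $N\to\infty$ and then $\varepsilon\to0$.

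*Proof of (2.3).* For any $e\in\mathcal A$,

$$
\int_I\|\mathsf G_i(w')e\mathsf G_j(w)\|_{HS}^2\,dE=\sum_{n,n'}|e_{nn'}|^2\int_I\frac{dE}{|N(\lambda_n-r_i)-w'|^2\,|N(\lambda_{n'}-r_j)-w|^2}.
$$

The integral on the right is always at most $C/N$. It is at most $C_\delta/N^2$ if $(\lambda_n,\lambda_{n'})$ is at distance at least $\delta$ from the arc $\Gamma=\{(r_i(E),r_j(E)):E\in I\}$. Letting $N\to\infty$ and then $\delta\to0$, we find that the upper limit of the left side is at most $C\nu_e(\Gamma)$.

If $i\ne j$, take $e=a$. Then $\nu_e(\Gamma)=0$ by (2.7).

If $i=j$, take $e=a-p(R)$. Then $\nu_e(\Gamma)\le\varepsilon^2$. Moreover $\|(p(R)-p(r_j))\mathsf G_j(w)\|=O(1/N)$, so $p(R)$ may be replaced by $p(r_j)$, and then by $\omega_{r_j}(a)$ as above. Let $\varepsilon\to0$. ∎

### 2.3. Proof of Corollary 1.1

By tightness, we may work along a subsequence as in Theorem 1.1, with $Q=R$. Let $\psi:[0,\infty]\to[0,1]$ be continuous. Let $S_N(\psi)$ be $1/N$ times the sum of $\psi$ over the gap ratios, an undefined ratio being set to $1$. Let $c(\psi)$ be the mean of $\psi$ for the sine process.

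For a configuration $\Pi$, sum $\psi$ over the gap ratios of consecutive triples contained in $(0,L)$. Divide by $L$, truncate at $L$, and call the result $F_L(\Pi)$. Each triple is counted for a set of energies of length at most $L/N$, so

$$
S_N(\psi)\ge\int_IF_L(\Pi_N^E)\,dE .
$$

Take $I$ to contain the support of $\mu$ almost surely. The function $F_L$ is bounded, and almost surely continuous for the sine process. The joint convergence established in Section 2.1 and the ergodicity of the sine process give

$$
\lim_{L\to\infty}\lim_{N\to\infty}\mathbb E\int_I\big|F_L(\Pi_N^E)-c(\psi)\varrho(E)\big|\,dE=0 .
$$

Since $\int\varrho=1$, it follows that $S_N(\psi)\ge c(\psi)-o(1)$ in probability. The same inequality for $1-\psi$ gives the reverse bound. ∎

## 3. The free field: algebraic results

Let $\mathcal D\supset\mathcal A$ be the free skew field. We use two facts about it.

- $\mathcal D$ is the universal localization of $\mathcal A$ at the full square matrices [Coh, Ch. 7]. That is, any homomorphism from $\mathcal A$ which makes these matrices invertible extends uniquely to $\mathcal D$.
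- Under finite free Fisher information, evaluation $\mathcal A\to\mathsf M$ extends to a homomorphism from $\mathcal D$ to the algebra of operators affiliated with $\mathsf M$. This is a theorem of Mai, Speicher and Yin [MSY].

We also need an elementary remark. If $S\in\mathcal A$ has degree $d\ge1$, then the words of length less than $d$ are right linearly independent over $\mathbb C[S]$. Indeed, the degree $|u|+jd$ of $uS^j$ determines $|u|$ and $j$. So the top homogeneous part of a relation would read $\big(\sum_{|u|=i}\gamma_uu\big)S_{\rm top}^j=0$, which is impossible in a domain. Clearing denominators gives independence over $\mathbb C(S)$.

**Lemma 3.1.** *Every element of $\mathcal D$ that commutes with $Q$ lies in $\mathbb C(R)$.*

*Proof.* Give $\mathcal D\otimes\mathcal D$ the bimodule structure $a(c\otimes c')b=ac\otimes c'b$. The homomorphism

$$
a\mapsto\begin{pmatrix}a&\partial_na\\0&a\end{pmatrix},\qquad \mathcal A\to\begin{pmatrix}\mathcal D&\mathcal D\otimes\mathcal D\\0&\mathcal D\end{pmatrix},
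$$

makes all full matrices invertible. Hence $\partial_n$ extends to a derivation $\mathcal D\to\mathcal D\otimes\mathcal D$.

Choose a word $x_nu_1$ of maximal length in $Q$. In this proof, $u$ runs over the words of length less than $\deg Q$. Write $\partial_nQ=\sum_uA_u\otimes u$, so that $A_{u_1}$ is a nonzero scalar. If $cQ=Qc$, then differentiation gives

$$
c\,\partial_nQ-(\partial_nQ)\,c=Q\,\partial_nc-(\partial_nc)\,Q. \tag{3.1}
$$

By the remark above, there is a right $\mathbb C(Q)$-linear map $\ell:\mathcal D\to\mathbb C(Q)$ with $\ell(u)=\delta_{u,u_1}$. The linear map $a\otimes b\mapsto\ell(b)a$ annihilates the right side of (3.1). Applying it to the left side gives

$$
A_{u_1}c=\sum_u\ell(uc)\,A_u .
$$

So $p(Q)c\in\mathcal A$ for some nonzero polynomial $p$. This element commutes with $Q$, and therefore lies in $\mathbb C[R]$. ∎

**Lemma 3.2.** *Assume finite free Fisher information. If the elements $c_u\in\mathsf M$ commute with $Q$ and $\sum_uu\,c_u=0$, then every $c_u$ is zero.*

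*Proof.* Consider the right vector space

$$
\mathcal K=\Big\{(\gamma_u):\ \gamma_u\in\mathcal D,\ \ \sum_uuQ^j\gamma_u=0\text{ for all }j\ge0\Big\}.
$$

It is stable under $\gamma\mapsto Q\gamma$. Suppose that $\mathcal K\ne0$. Take a nonzero $\gamma\in\mathcal K$ with minimal support, normalized so that one entry is $1$. Then $Q\gamma-\gamma Q\in\mathcal K$ has smaller support, and so vanishes. By Lemma 3.1, each $\gamma_u$ lies in $\mathbb C(R)$. The relation $\sum_uu\gamma_u=0$ now contradicts the remark above.

Thus $\mathcal K=0$. Consequently, finitely many rows of $(uQ^j)_{j,u}$ form a matrix with a left inverse over $\mathcal D$. By [MSY], this matrix also has a left inverse over the affiliated operators. It annihilates $(c_u)$, since

$$
\sum_uuQ^jc_u=\Big(\sum_uuc_u\Big)Q^j=0 .
$$

Hence every $c_u$ vanishes. ∎

## 4. Proof of Theorem 1.2: analysis of the Schwinger–Dyson equations

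### 4.1. Absolute continuity

*Proof of Proposition 2.1.* This argument does not use absolute continuity. Let $S$ be the set of $r$ at which $\sigma_b(r)=0$ for every word $b$. Put $c_u=\mathsf E_R(L_u)\mathbf 1_S(R)$. For every word $b$,

$$
\varphi\Big(b\sum_uu\,c_u\Big)=\int_S\sigma_b\,d\mu=0 .
$$

Hence $\sum_uuc_u=0$. Lemma 3.2 gives $c_{u_0}=L_{u_0}\mathbf 1_S(R)=0$, so $\mu(S)=0$. ∎

Let $\mu_s$ be the singular part of $\mu$. For $\mu_s$-almost every $r$, we have $|m(r+i\eta)|\to\infty$ as $\eta\downarrow0$. Poltoratski's theorem [Pol] states that, for $\theta\in L^1(\mu)$ and $\mu_s$-almost every $r$,

$$
\lim_{\eta\downarrow0}\frac1{m(r+i\eta)}\int\frac{\theta(\lambda)\,d\mu(\lambda)}{\lambda-r-i\eta}=\theta(r).
$$

Divide (1.6) by $m(z)^2$, and let $z=r+i\eta\to r$. The terms linear in $g_z$ disappear. We obtain $\sigma_b(r)=0$ for every word $b$ and $\mu_s$-almost every $r$.

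By Proposition 2.1, $\mu_s=0$. The distribution of $Q$ is the image of $\mu$ under the nonconstant polynomial $f$, so it is absolutely continuous too. This proves part 1.

### 4.2. The commutant

Let $\mathcal C$ be the algebra of elements of $\mathsf M$ commuting with $Q$. Fix $c\in\mathcal A$, and let $y\in\mathcal C$ be its conditional expectation onto $\mathcal C$. Such elements $y$ are dense in $L^2(\mathcal C)$. It therefore suffices to prove that $y\in W^*(R)$.

Let $\hat\varrho,\hat\omega,\hat g$ be the analogues of $\varrho,\omega,g$ for $Q$. Write $\partial Q=\sum_\alpha A_\alpha\otimes B_\alpha$, and put

$$
T_z(e)=\varphi\big((Q-z)^{-1}c\,(Q-\bar z)^{-1}e\big).
$$

Equation (1.3), applied to $(Q-z)^{-1}c(Q-\bar z)^{-1}b$, reads

$$
T_z(b\xi)-\sum T_z(b')\varphi(b'')=\sum\hat g_z(c')\hat g_{\bar z}(bc'')-\sum_\alpha\big[\hat g_z(A_\alpha)T_z(bB_\alpha)+T_z(A_\alpha)\hat g_{\bar z}(bB_\alpha)\big]. \tag{4.1}
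$$

For $e\in L^2(\mathsf M)$, the spectral theorem for left and right multiplication by $Q$ gives

$$
T_z(e)=\iint\frac{d\nu(\lambda,\lambda')}{(\lambda-z)(\lambda'-\bar z)}
$$

for a finite complex measure $\nu$. The part of $\nu$ on the diagonal is $\hat\omega_\lambda(ye)\hat\varrho(\lambda)\,d\lambda$.

Take $z=E\pm i\eta$. The integral $\int\frac{\eta\,dE}{|\lambda-z||\lambda'-z|}$ is at most $\pi$, and tends to zero with $\eta$ if $\lambda\ne\lambda'$. On the diagonal the kernel is the Poisson kernel. Therefore, *for both signs*,

$$
\eta\,T_{E\pm i\eta}(e)\longrightarrow\pi\hat\varrho(E)\,\hat\omega_E(ye)\qquad\text{in }L^1(dE).
$$

The functions $\hat g_{E\pm i\eta}(a)$ have finite limits almost everywhere, and these limits differ by $2\pi i\hat\varrho(E)\hat\omega_E(a)$.

Multiply (4.1) by $\eta$, and let $\eta\downarrow0$ along a suitable sequence. The first sum on the right disappears. The left side has the same limit for both signs, so subtracting the two resulting identities eliminates $\xi$. For almost every $E$ with $\hat\varrho(E)>0$, we are left with

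$$
\sum_\alpha\hat\omega_E(A_\alpha)\,\hat\omega_E(ybB_\alpha)=\sum_\alpha\hat\omega_E(yA_\alpha)\,\hat\omega_E(bB_\alpha).
$$

Integrate this against $\hat\varrho(E)\,dE$. Since $\varphi$ is tracial and $b$ is arbitrary,

$$
\sum_\alpha B_\alpha\big(\mathsf E_Q(A_\alpha)\,y-\mathsf E_Q(yA_\alpha)\big)=0. \tag{4.2}
$$

Write $\frac{f(s)-f(t)}{s-t}=\sum f_{ij}s^it^j$. Then $\partial Q=\sum_{i,j,u}f_{ij}R^iL_u\otimes uR^j$. So (4.2) has the form $\sum_uuc_u=0$, with

$$
c_u=\sum_{i,j}f_{ij}R^j\big(\mathsf E_Q(R^iL_u)\,y-\mathsf E_Q(yR^iL_u)\big)\in\mathcal C .
$$

Lemma 3.2 gives $c_{u_0}=0$. Since $L_{u_0}$ is a nonzero scalar, this implies

$$
\theta(R)\,y\in W^*(R),\qquad\text{where}\quad\theta(R)=\sum_{i,j}f_{ij}R^j\,\mathsf E_Q(R^i).
$$

It remains to see that $\theta(R)$ is injective. Conditionally on $f(r)=E$, the measure $\mu$ is carried by the finitely many real roots of this equation. Let $\pi(r)$ be the conditional mass of the root $r$. It is positive for $\mu$-almost every $r$.

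The divided difference of $f$ between two distinct roots is zero, so $\theta(r)=\pi(r)f'(r)$. This is nonzero $\mu$-almost everywhere, because $\mu$ has no atoms. Hence $y\in W^*(R)$, and Theorem 1.2 is proved. ∎

## 5. Spectral curves

### 5.1. Proof of Theorem 1.3

We derive a finite polynomial system for a matrix-valued generating series. This follows the use of proper algebraic systems in [SS], combined with the usual elimination of one matrix from the loop equations [Eyn].

Adding a constant to $Q$ changes the series by a rational transformation. So we may assume that $Q$ has no constant term.

Form a directed graph with a base vertex $0$. For each monomial $\gamma u$ of $Q$, attach a cycle at $0$ spelling the word $u$. Give its first edge weight $z\gamma$ and its other edges weight $1$. Let $A_x,A_y$ be the weighted adjacency matrices of the edges labelled $x$ and $y$. Define

$$
\mathcal R=\big(1-\epsilon(A_xx+A_yy)\big)^{-1},\qquad\Gamma(a)=\varphi(a\mathcal R),
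$$

where $\varphi$ is applied entrywise. The entries of $\Gamma(a)$ lie in $\mathbb K[z][[\epsilon]]$. Decomposing closed paths at their visits to $0$ gives

$$
\Gamma(1)_{00}=F(\epsilon,z):=\sum_{n\ge0}z^n\varphi\big(Q(\epsilon x,\epsilon y)^n\big).
$$

The definition of $\mathcal R$, and (1.3) applied to $a\mathcal Rb$, give

$$
\Gamma(a)=\varphi(a)1+\epsilon\big(A_x\Gamma(ax)+A_y\Gamma(ay)\big), \tag{5.1}
$$

$$
\Gamma(b\xi_la)=\sum\varphi(a')\Gamma(ba'')+\sum\Gamma(b'a)\varphi(b'')+\epsilon\,\Gamma(a)A_l\Gamma(b). \tag{5.2}
$$

Here $l\in\{x,y\}$, the primes refer to $\partial_l$, and $\xi_x=V'(x)-\tau y$, $\xi_y=W'(y)-\tau x$.

Put $p=\deg V'$ and $p'=\deg W'$, so that $pp'\ge2$. Give $x$ weight $1$ and $y$ weight $p$. Let $\mathcal B_n$ be the unital $\mathbb K[\epsilon,z]$-algebra generated by $A_x$, $A_y$ and the matrices $\Gamma(u)$ for words $u$ of weight less than $n$. By (5.2), $\Gamma(b\xi_la)\in\mathcal B_n$ whenever $a,b$ are words of total weight less than $n$.

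Use this first with $l=x$. Modulo $\mathcal B_n$, a letter $y$ in a word of weight $n$ may be replaced by a nonzero multiple of $x^p$. Hence every word $u$ of weight $n$ satisfies

$$
\Gamma(u)\equiv\gamma_u\Gamma(x^n)\pmod{\mathcal B_n},\qquad\gamma_u\in\mathbb K\setminus\{0\}.
$$

Now let $n\ge pp'$. The element $x^{n-pp'}\xi_y$ has exactly one word of weight $n$, and its other words have smaller weight. Using (5.2) with $l=y$, we get $\Gamma(x^n)\in\mathcal B_n$. By induction, every $\Gamma(u)$ is a polynomial in $A_x$, $A_y$ and the matrices $\Gamma(x^j)$ with $j<pp'$.

Let $\gamma$ be the vector of entries of these finitely many matrices. Equation (5.1) becomes

$$
\gamma=\gamma_0+\epsilon\,\Phi(\gamma,\epsilon,z),
$$

with $\gamma_0$ constant and $\Phi$ polynomial. The Jacobian determinant of this system equals $1$ modulo $\epsilon$, so it is nonzero. Hence every derivation of $\mathbb K(\epsilon,z,\gamma)$ over $\mathbb K(\epsilon,z)$ vanishes. In characteristic zero, this means that the entries of $\gamma$ are algebraic over $\mathbb K(\epsilon,z)$.

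So $F$ satisfies a nonzero polynomial equation, which we may take not to be divisible by $\epsilon-1$. Since $F\in\mathbb K[\epsilon][[z]]$, we can set $\epsilon=1$. This gives a nonzero equation for $F(1,z)$. ∎

### 5.2. Proof of Corollary 1.2

The model is confined by Lemma A.1. Guionnet [Gui, Theorem 1.1] proved that the spectral measures of $X$ and $Y$ converge to deterministic limits when both potentials are bounded below by $c_1x^4+c_2$ with $c_1>0$. Her normalization $\tau=1$ is obtained by rescaling $X$.

Thus all limit points $\varphi$ have the same moments $\varphi(x^j)$. By (1.3) and traciality,

$$
\tau\,\varphi(ya)=\varphi(V'(x)a)-\varphi\otimes\varphi(\partial_xa). \tag{5.3}
$$

By induction on the number of letters $y$, these moments determine $\varphi$. So $\varphi_N$ converges in probability.

By Theorem 1.3, the Stieltjes transform of any observable satisfies a polynomial equation, which we may take to be real and squarefree. Remove from $\mathbb R$ the zeros of its discriminant and leading coefficient. The transform continues analytically across each remaining interval. There its boundary value is a simple root of a real polynomial, so it is either real throughout the interval or nowhere real. Together with Theorem 1.2, this proves the corollary. ∎

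## Appendix A. Confinement

Norm bounds for non-convex potentials are due to Guionnet and Maurel-Segala [GM]. We give a short proof in the form used above.

**Lemma A.1.** *Let $K=\infty$ and $P=\sum_lc_lx_l^{d_l}+P_0$, with $c_l>0$ and $d_l\ge2$ even. Suppose that every word $x_{l_1}\cdots x_{l_n}$ occurring in $P_0$ satisfies $\sum_i1/d_{l_i}<1$. Then the model is confined.*

*Proof.* The Hölder and Young inequalities give $\operatorname{Tr}P\ge c\sum_l\operatorname{Tr}X_l^{d_l}-CN$. So (1.1) is well defined and has all moments.

Let $\mathbf G$ be an independent tuple with density proportional to $e^{-N\sum_l\operatorname{Tr}G_l^2/2}$, and put $\mathbf T=\mathbf X+\mathbf G$. Integration by parts in the conditional law of $\mathbf X$ given $\mathbf T$ yields

$$
\mathbb E\big[\xi_l(\mathbf T-\mathbf G)-G_l\,\big|\,\mathbf T\big]=0 .
$$

Let $\Lambda=\max_l\|T_l\|^{d_l}$. Choose $l$ attaining the maximum, and a unit eigenvector $e$ of $T_l$ whose eigenvalue $\lambda$ satisfies $\lambda^{d_l}=\Lambda$. Take the $(e,e)$ entry of the last identity, multiply by $\lambda$, and expand.

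The leading term is $c_ld_l\Lambda$. Every other term is bounded by

$$
C(1+\Lambda)^{1-\varepsilon}\,\mathbb E\big[(1+\|\mathbf G\|)^D\,\big|\,\mathbf T\big],
$$

where $C,D,\varepsilon>0$ depend only on $P$. Hence $(1+\Lambda)^\varepsilon\le C'\,\mathbb E[(1+\|\mathbf G\|)^D\mid\mathbf T]$.

Since $\|\mathbf G\|\to2$ in every $L^p$, the right side converges in probability to a constant. So $\|\mathbf T\|$, and therefore $\|\mathbf X\|$, is bounded by a constant with probability tending to one. ∎
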